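\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand\Ac{\mathcal{A}}
\newcommand\BB{\mathcal{B}}
\newcommand\Cb{\mathbb{C}}
\newcommand\DD{\mathcal{D}}
\newcommand\EE{\mathcal{E}}
\newcommand\FF{\mathcal{F}}
\newcommand\GG{\mathcal{G}}
\newcommand\Kb{\mathbb{K}}
\newcommand\Lb{\mathbb{L}}
\newcommand\LL{\mathcal{L}}
\newcommand\N{\mathbb{N}}
\newcommand\PP{\mathcal{P}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\Sc{\mathcal{S}}
\newcommand\Tb{\mathbb{T}}
\newcommand\TT{\mathcal{T}}
\newcommand\WW{\mathcal{W}}
\newcommand\Z{\mathbb{Z}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\numberwithin{equation}{section}
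\newtheorem{theorem}[equation]{Theorem}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{question}{Question}

\begin{document}

\title[Spectral Multiplicity for Hecke Operators]{Spectral Multiplicity for Hecke Operators on Newforms of Large Weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{spectrum, Hecke operator, multiplicity, newform, eigencurve}

\subjclass[2020]{11F11 (primary); 11F33, 11F46, 11F80 (secondary).}

\begin{abstract}
Fix a positive integer $q$ and an odd prime $p \nmid q$. We show that in every weight, all but $O_{p,q}(1)$ of the holomorphic newforms of level $q$ and principal character are determined up to quadratic twist by their $p$-th Hecke eigenvalue. In particular, the number of repeated eigenvalues of $T_p$ on cusp forms of level one is bounded independently of the weight. Apart from the bounded exceptional set, which cannot be avoided in general, this proves the analogue for $T_p$ of Humphries' conjecture that spectral multiplicity is caused only by quadratic twisting.
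\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main Results}

Let $q$ be a positive integer and $p$ a prime not dividing $q$. We write $\BB_k^{\ast}(\Gamma_0(q))$ for the set of holomorphic newforms $f = \sum a_f(n) e(n\tau)$ of even weight $k$, level $q$, and principal character. The numbers $a_f(p)$ form the new part of the spectrum of the Hecke operator $T_p$, the $p$-adic counterpart of the Laplacian. The trace formula says equally little about multiplicities for the two operators. It gives the bound $O(t/\log t)$ for a Laplacian eigenvalue $1/4 + t^2$, and the bound $O(k/\log k)$ for an eigenvalue of $T_p$ \cite{MS}, on a space whose dimension is of order $k$.

For $q = 1$, both spectra are expected to be simple; for $T_p$, this is part of Maeda's conjecture. Humphries \cite{Hum} showed that at non-squarefree levels, quadratic twisting can give multiplicity to a positive proportion of either spectrum. He conjectured that twisting is essentially the only source of multiplicity for the Laplacian, and the only obstruction to telling newforms apart by their first Hecke eigenvalues. At squarefree level, the latter prediction is the stability conjecture of Chow and Ghitza \cite{CG}.

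\begin{question}
Does $a_f(p)$ determine $f \in \BB_k^{\ast}(\Gamma_0(q))$ up to quadratic twist?
\end{question}

We show that it does, with a bounded number of exceptions.

\begin{theorem}\label{mainthm}
Let $q$ be a positive integer and let $p \nmid q$ be an odd prime. There is a constant $C = C(p,q)$ such that for every even $k \geq 2$, all but at most $C$ newforms $f \in \BB_k^{\ast}(\Gamma_0(q))$ have the following property: every newform $g$ of weight $k$, level dividing $q$, and principal character with $a_g(p) = a_f(p)$ is equal to $f$ or to a quadratic twist of $f$.
\end{theorem}

A nontrivial quadratic twist of a newform of squarefree level and principal character never has squarefree level, so we deduce the following.

\begin{corollary}\label{maincor}
If $q$ is squarefree, then in every weight, all but at most $C(p,q)$ of the eigenvalues of $T_p$ on the newspace of level $q$, counted with multiplicity, are simple.
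\end{corollary}

Newforms with complex multiplication show that one cannot take $C = 0$ in Theorem \ref{mainthm}, even for large $k$; see Section \ref{consect}. We also show there that at squarefree level, $a_f(p)$ generates the Hecke field of $f$ once this field has degree greater than $C$. Our method says nothing about the Laplacian, and we do not treat $p = 2$.

\subsection{Method of Proof}

Let $\Tb$ be the $p$-adic Hecke algebra of tame level $\Gamma_0(q)$, normalised as in Section \ref{Heckesect}. Newforms define points of $\Spec \Tb$, and $\Tb$ carries a two-dimensional pseudorepresentation $(\tr,\det)$ of $\Gal(\overline{\Q}/\Q)$. We prove that a general point is determined up to twist by its restriction to a decomposition group $G_p$ at $p$.

\begin{theorem}\label{padicthm}
There is an element $\delta \in \Tb$ with the following properties.
\begin{enumerate}
\item The number of newforms $f \in \BB_k^{\ast}(\Gamma_0(q))$ with $\delta(f) = 0$ is bounded independently of $k$.
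\item If the pseudorepresentations at two $\overline{\Q}_p$-points $y,y'$ of $\Spec \Tb$ agree on $G_p$, and $\delta(y) \neq 0$, then $\tr^2/\det$ is the same function on $\Gal(\overline{\Q}/\Q)$ at $y$ as at $y'$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Suppose that $\delta(f) \neq 0$ and $a_g(p) = a_f(p)$. The $p$-adic representations $\rho_f$ and $\rho_g$ are crystalline at $p$, and their semisimplifications on $G_p$ depend only on $k$ and $a_f(p)$. By Theorem \ref{padicthm}, their adjoint representations are isomorphic. Hence $\rho_g \cong \rho_f \otimes \chi$ for some character $\chi$, and $\chi^2 = 1$ since the determinants agree.
\end{proof}

To prove Theorem \ref{padicthm}, we pass by Zariski density to newforms whose character has large conductor $p^r$, and study the pairs $(f,g)$ with $a_f(p) = a_g(p)$. This set of pairs is Galois stable, so sums of $a_f(m) a_g(m')$ over it are integers. Were these sums $p$-adically analytic in $k$ on a large disc, an argument of Borel--Dwork type would make them finite exponential sums in $k$. The pairs would then satisfy a trace formula of the same shape as that of Eichler and Selberg. The class numbers in this formula are the Fourier coefficients of a Siegel modular form of weight two, whose singular coefficients force $g$ to be a twist of $f$ (Section \ref{Siegelsect}).

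The difficulty is that accidental coincidences destroy analyticity, while discarding them destroys integrality. To locate them, we interpolate newforms in two variables, the weight and the integer part of the slope (Section \ref{interpsect}). Outside a set of weights of density zero, the accidents lie on a number of lines that is bounded independently of $r$ (Section \ref{linesect}). This suffices for the trace formula (Section \ref{tracesect}).

\subsection{Earlier Results on the Multiplicity of Hecke Eigenvalues}

The bound of Murty and Sinha \cite{MS} is an effective form of Serre's equidistribution theorem \cite{Se97}; see \cite{KMRX} for a recent version on Atkin--Lehner subspaces. Such bounds do not produce a single simple eigenvalue. For the particular eigenvalue $0$, Calegari and Talebizadeh Sardari \cite{CS} showed that a fixed level has only finitely many non-CM newforms of even weight with $a_f(p) = 0$, when $p$ is odd. We take from their work the idea of viewing $a_f(p)$ as a local Galois representation and using the finiteness of global over local deformation rings. Finiteness bounds the fibres of the restriction map; the content of Theorem \ref{padicthm} is that a general fibre consists of twists.

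Several other ideas are borrowed. Liu, Wan, and Xiao \cite{LWX} combined Atkin--Lehner symmetry with slopes near the boundary of weight space. Hida \cite{Hi} played archimedean bounds against $p$-adic families to detect complex multiplication, and Lemma \ref{killlemma} is in this spirit. Lemma \ref{BDlemma} is a variant of the rationality criterion in \cite{Dw}, and the count of lattice points in Section \ref{linesect} is a $p$-adic form of Jarn\'{\i}k's \cite{Ja}. The deeper results that we quote are collected in Section \ref{backsect}. Among them, \cite{DY} and, for $p = 3$ only, \cite{Zh} are cited as preprints.

\section{Some Background on $p$-adic Modular Forms}\label{backsect}

\subsection{Definitions}

From now on $p$ is odd, $p \nmid q$, and all constants may depend on $p$ and $q$. We fix an isomorphism $\Cb_p \cong \Cb$. We write $|\cdot|$ and $v$ for the $p$-adic absolute value and valuation, $|\cdot|_{\infty}$ for the complex absolute value, and $\N = \{0,1,2,\ldots\}$. Let $x$ be the identity character of $\Z_p^{\times}$, let $\omega$ be the Teichm\"{u}ller character, and put $\langle x \rangle = x/\omega$.

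For $r \geq 2$, let $\Psi_r$ be the set of primitive characters modulo $p^r$. For $\psi \in \Psi_r$ and $k \geq 2$, let $\BB(k,\psi)$ be the set of newforms of weight $k$, character $\psi$, and level $q'p^r$ with $q' \mid q$. If $f \in \BB(k,\psi)$, then by \cite{AL} its complex conjugate $\overline{f} \in \BB(k,\psi^{-1})$ satisfies
\begin{equation}\label{AL}
a_{\overline{f}}(\ell) = \psi^{-1}(\ell) a_f(\ell) \quad (\ell \nmid pq), \qquad a_{\overline{f}}(p) = p^{k - 1}/a_f(p).
\end{equation}
The \emph{slope} of $f$ is $v(a_f(p)) \in [0,k - 1]$. We call $(f,g) \in \BB(k,\psi)^2$ \emph{coincident} if $a_f(p) = a_g(p)$. This holds if and only if $\rho_f$ and $\rho_g$ have the same semisimplification on $G_p$, and $\rho_f|_{G_p}$ is irreducible unless the slope is $0$ or $k - 1$; see \cite{Sa,BB}.

Let $\TT$ be the polynomial ring over $\Z$ in the variables $U$ and $T_{\ell}, D_{\ell}$ for primes $\ell \nmid pq$. We evaluate these at $f$ as $a_f(p)$, $a_f(\ell)$, and $\psi(\ell) \ell^{k - 1}$. We grade $\TT$ and $\Ac = \TT \otimes \TT$ multiplicatively by giving the variables the \emph{norms} $p$, $\ell$, and $\ell^2$. For $(m,q) = 1$ there is an element $T_m \in \TT$, homogeneous of norm $m$, with value $a_f(m)$. If $F \in \Ac$ is homogeneous of norm $\nu$, then $F(f,g)$ is an algebraic integer, and $|F(f,g)|_{\infty} \ll_F \nu^{(k - 1)/2}$ by Deligne's bound.

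\subsection{The Hecke Algebra}\label{Heckesect}

Consider the completed first cohomology of the open modular curves of tame level $\Gamma_0(q)$ \cite{Em}. Let $\widetilde{H}$ be the subspace fixed by the central subgroup $1 + p\Z_p$. It is an admissible Banach representation of $K = \GL_2(\Z_p)/(1 + p\Z_p)$, and its locally algebraic vectors come from classical forms. Let $M$ be the dual of its unit ball, and let $\Tb$ be the completed Hecke algebra away from $pq$. This ring is reduced, noetherian, and flat over $\Z_p$. Let $\Lb \subset \Tb$ be the closed subalgebra generated by the values of $\tr$ and $\det$ on $G_p$.

A classical or overconvergent eigenform $f$ of tame level $\Gamma_0(q)$ has a unique twist by a character of $1 + p\Z_p$ that defines a point of $\Spec \Tb$. We write $t(f)$ for the value of $t \in \Tb$ at this point. Twisting by $\omega$ is an automorphism of $\Tb$, whose fixed ring we call $\Tb_0$. Elements of $\Tb_0$ are unaffected by twisting $f$ by any character of $\Z_p^{\times}$; we give them norm $1$.

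Each $f \in \BB(k,\psi)$ gives a copy, in $\widetilde{H} \otimes \overline{\Q}_p$, of the irreducible representation $W_{k,\psi}$ of $K$ obtained by twisting $\Sym^{k - 2} \otimes \Ind_{K_0(p^r)}^{\GL_2(\Z_p)} \psi$. It has dimension $(k - 1)(p + 1)p^{r - 1}$.

\begin{proposition}\label{inputprop}
\begin{enumerate}
\item The ring $\Tb$ is finite over $\Lb$.
\item Let $f \in \BB(k,\psi)$ have slope in $(0,k - 1)$. Every $\overline{\Q}_p$-point of $\Spec \Tb$ that agrees with $f$ on $\Lb$ comes from some $g \in \BB(k,\psi)$.
\item The Krull dimension of $\Tb$ is at most $3$. The Eisenstein, CM, and ordinary points lie in a closed subset of dimension at most $2$.
\item For fixed $\psi$, the eigenforms of level $qp^r$, character $\psi$, and weight $k \geq 2$, together with their twists by powers of $\omega$, are Zariski dense in $\Spec \Tb$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a real quadratic field in which $p$ splits, and consider the completed Hecke algebras, with fixed central character, of the totally definite quaternion algebra over it that is unramified at all finite places. Pan \cite[\S 3.5]{Pa} proves that these are finite over the product of the local pseudodeformation rings above $p$. He also proves that a point that is absolutely irreducible and de Rham with distinct Hodge--Tate weights at these places is classical. The residual case for $p = 3$ excluded there is covered by \cite{PT,Zh}.

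Base change and the Jacquet--Langlands correspondence map a finite product of these algebras to the cuspidal quotient of $\Tb$. The map is finite because $\tr(\sigma)^2 = \tr(\sigma^2) + 2\det(\sigma)$. The Eisenstein quotient is finite over $\Lb$ by inspection, and (1) follows. In (2), the point is modular by Pan's theorem and cyclic descent. Its weight, character, and level at $p$ are read off from $G_p$, and its tame level divides $q$ because conductors do not increase under specialisation.

The second claim in (3) follows from class field theory and Hida theory. At a non-CM newform the adjoint Bloch--Kato Selmer group vanishes \cite{NT}, so the deformation space with fixed determinant is smooth of dimension $2$ over $\Q_p$ \cite{Al}. Classical points are dense, which gives the first claim.

The cohomology of a virtually free group is a quotient of finitely many copies of the coefficients, so $\widetilde{H}$ is a quotient of finitely many copies of $C(K,\Q_p)$. The matrix coefficients of the representations $W_{k,\psi} \otimes (\omega \circ \det)^i$ have no common zero. Their span is a module over the algebra spanned by the corresponding coefficients with the induced factor omitted, and this algebra separates points. The span is therefore dense by the $p$-adic Stone--Weierstrass theorem, which proves (4).
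\end{proof}

Let $\GG(p^s)$ be the principal congruence subgroups of $\SL_2(\Z_p)$. The group $\GG = \GG(p)$ is open in $K$, and $M$ is finitely generated over $\Z_p[[\GG]]$. Fu \cite[Theorem 1.4]{Fu} proves that a finitely generated $\Z_p[[\GG]]$-module $Q$ of rank $\varrho$ satisfies
\begin{equation}\label{Fu}
\dim_{\Q_p} H_0\left(\GG, Q \otimes \Sym^{k - 2} \Q_p^2\right) = \varrho(k - 1) + O_Q(1).
\end{equation}
We also use Harris's bound in the form given in \cite[\S 2]{CE}: a finitely generated torsion $\mathbb{F}_p[[\GG]]$-module $\overline{Q}$ satisfies
\begin{equation}\label{Harris}
\dim_{\mathbb{F}_p} H_0\left(\GG(p^s), \overline{Q}\right) \ll_{\overline{Q}} p^{2s}.
\end{equation}

\subsection{The Eigencurve}

Let $\WW$ be the space of characters $\kappa$ of $\Z_p^{\times}$. It is a union of open discs with coordinate $w = \kappa(1 + p) - 1$. Forms in $\BB(k,\psi)$ have weight $\psi x^k$, which lies on a circle $|w| = \text{constant}$ depending only on $r$. We use the following facts about the eigencurve of tame level $\Gamma_0(q)$.

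\begin{enumerate}
\item[(E1)] There are an integer $d$ and a union of annuli $\WW^{\partial} = \{\varrho_0 < |w| < 1\}$ over which the locus of positive slope is a disjoint union of pieces $X_1,X_2,\ldots$, each finite and flat of degree at most $d$. On $X_i$ the slope is $\alpha_i v(w)$, where $0 < \alpha_1 < \alpha_2 < \cdots \to \infty$. This is the halo theorem of Diao and Yao \cite[Theorem 1.2]{DY}, which extends \cite{LWX}.
\item[(E2)] Every nonordinary irreducible component has infinite degree over $\WW$; see \cite[Theorem 1.1]{HN} and \cite[Corollary 1.4]{DY}.
\item[(E3)] For $k \geq 2$, the operator $\theta^{k - 1}$, which multiplies the $n$-th Fourier coefficient by $n^{k - 1}$, embeds the finite slope overconvergent forms of weight $\psi x^{2 - k}$ in those of weight $\psi x^k$. Every eigensystem in the cokernel is classical, as is every form of slope less than $k - 1$ \cite{Co}.
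\end{enumerate}
We always take $r \geq 6$ so large that $\psi x^k \in \WW^{\partial}$.

Over each component of $\WW$ there are finitely many ordinary families, cuspidal or Eisenstein. We regard them as homomorphisms $\xi$ from $\TT$ to a finite normal extension $\widetilde{\Lambda}$ of $\Z_p[[w]]$. Their \emph{duals} are defined by
\[\xi^{\vee}(T_{\ell})(\kappa) = \frac{\kappa(\ell)}{\ell} \, \xi(T_{\ell})(x^2/\kappa), \quad \xi^{\vee}(D_{\ell})(\kappa) = \frac{\kappa(\ell)}{\ell}, \quad \xi^{\vee}(U)(\kappa) = \frac{1}{\xi(U)(x^2/\kappa)},\]
and we enlarge $\widetilde{\Lambda}$ to contain their values. By (E3) and \eqref{AL}, we have:
\begin{enumerate}
\item[(E4)] Take an eigensystem of weight $\psi x^k$ and slope $k - 1$, and divide its values on elements of norm $\nu$ by $\nu^{k - 1}$. The result is a specialisation at $\psi x^{2 - k}$ of an ordinary family or of the dual of one.
\end{enumerate}

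\section{The Exceptional Curve}

Consider the first projection $\Spec(\Tb \otimes_{\Lb} \Tb) \to \Spec \Tb$, which is finite. The generic point of a three-dimensional component of $\Spec \Tb$ lies over a generic point of $\Spec \Lb$. As our rings are reduced and flat over $\Z_p$, the projection is \'{e}tale there. By Proposition \ref{inputprop} and prime avoidance, we may therefore fix $\delta$ such that
\begin{itemize}
\item $\dim \Tb/\delta\Tb \leq 2$;
\item $\delta$ vanishes at the Eisenstein, CM, and ordinary points;
\item the projection is finite \'{e}tale over $\Spec \Tb[1/p\delta]$.
\end{itemize}
Replacing $\delta$ by the product of its twists, we may assume that $\delta \in \Tb_0$. The degree of the projection is locally constant and invariant under twisting, so it is an element $\mathfrak{m} \in \Tb_0[1/p\delta]$. If $f \in \BB(k,\psi)$ and $\delta(f) \neq 0$, then neither $f$ nor $\overline{f}$ is ordinary. By Proposition \ref{inputprop}(2), the fibre over $f$ then consists of the coincident pairs $(f,g)$, so that
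\begin{equation}\label{degree}
\mathfrak{m}(f) = \#\{g \in \BB(k,\psi) : a_g(p) = a_f(p)\}.
\end{equation}

\begin{lemma}\label{torsionlemma}
The function $\delta$ does not vanish identically on any nonordinary component of the eigencurve, and $M/\delta M$ is a torsion $\Z_p[[\GG]]$-module.
\end{lemma}

\begin{proof}
Fix $r$. We claim that the number of $f \in \BB(k,\psi)$ with $\psi \in \Psi_r$ and $\delta(f) = 0$ is bounded independently of $k$. The conjugates of $f$ over $\Q_p(\psi)$ have the same slope, so $f$ has degree at most $d$ over $\Q_p(\psi)$ by (E1). Our points thus lie in a fixed affinoid of the rigid space $\delta = 0$, which has dimension at most one. On a smooth finite cover, the pseudorepresentation comes from a representation. Sen's theorem \cite{Sen} then provides an analytic function with value $(k - 1)^2$ at classical points of weight $k$. On each irreducible component, this function either is constant or takes each value a bounded number of times. This proves the claim.

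The first assertion now follows from (E1)--(E3), since a component of infinite degree contains arbitrarily many forms in $\BB(k,\psi)$ for suitable large $k$.

Suppose that $M/\delta M$ has positive rank. Let $\GG' \subset \SL_2(\Z_p)$ consist of the matrices with diagonal entries in $1 + p\Z_p$ and lower left entry in $p^r\Z_p$. It is conjugate to an open subgroup of $\GG$. Twist $M/\delta M$ by a character of conductor $p^r$ of the lower right entry, induce to $\GG$, and apply \eqref{Fu}. We obtain $\gg k$ independent locally algebraic embeddings in the kernel of $\delta$. They come from twists of eigenforms of weight $k$, level $qp^r$, and character in $\Psi_r$. Each eigenform contributes a bounded amount, and boundedly many are Eisenstein, so this contradicts the claim.
\end{proof}

Each $f \in \BB_k^{\ast}(\Gamma_0(q))$ with $\delta(f) = 0$ gives a $\GG$-embedding of $\Sym^{k - 2}$ in the kernel of $\delta$. Thus \eqref{Fu} and Lemma \ref{torsionlemma} prove Theorem \ref{padicthm}(1). We also need to count forms at which $\delta$ is merely small.

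\begin{lemma}\label{smalllemma}
For each $k_0 \geq 2$ there is a constant $A(k_0)$, and for each $e \geq 1$ a constant $C_e$, such that the following holds when $r$ is large in terms of $k_0$ and $e$. Let $\mathcal{X}$ be a set of forms in the sets $\BB(k,\psi)$ with $k \leq k_0$ and $\psi \in \Psi_r$. Suppose that $\mathcal{X}$ has at most $r$ members in each $\BB(k,\psi)$, that these have distinct slopes, and that $v(\delta(f)^e) \geq A(k_0) r$ for all $f \in \mathcal{X}$. Then, with $k_f$ the weight of $f$,
\[\sum_{f \in \mathcal{X}} (k_f - 1) \leq C_e k_0^2 p^r.\]
\end{lemma}

\begin{proof}
Each $W_{k,\psi}$ is isomorphic to at most one other. At the cost of a factor $2$, we may assume that those that occur are pairwise nonisomorphic. Work over a large finite extension of $\Q_p$, with ring of integers $\mathcal{O}$. Let $V$ be the direct sum of the copies of $W_{k,\psi}$ attached to $f \in \mathcal{X}$, with the norm induced from $\widetilde{H}$. In this proof, $O(r)$ denotes a quantity bounded by $r$ times a constant depending on $k_0$.

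The image of $\mathcal{O}[K]$ in $\prod \operatorname{End}(W_{k,\psi})$ contains $p^{O(r)}$ times a maximal order. Indeed, the logarithms of the upper and lower unipotent matrices with entry $p^r$ are polynomials in these matrices with bounded denominators. They are $p^r$ times generators of $\mathfrak{sl}_2$, and so give $p^{O(r)}$ times a maximal order in $\prod_k \operatorname{End}(\Sym^{k - 2})$. Using these elements to cancel the algebraic factors, we are left with the group ring of $\GL_2(\Z/p^r\Z)$, and this contains the order of the group times a maximal order.

Let $v_f$ be the highest weight vector attached to the newform $f$. By using matrix units, we see that the norm of $\delta^e$ on $V$ is at most $p^{O(r)}$ times its largest norm on the span of the $v_f$ with a given $(k,\psi)$. On such a span, $U_p$ has norm at most one and has at most $r$ eigenvalues, with distinct valuations in $[0,k_0]$. By Lagrange interpolation, the projections to the $v_f$ have norm at most $p^{k_0 r}$. For a suitable $A(k_0)$, the norm of $\delta^e$ on $V$ is therefore at most $p^{-r}$.

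Put $Q = M/\delta^e M$, and choose $\mu$ such that $p^{\mu} Q$ has no $p$-torsion. By Lemma \ref{torsionlemma}, $\overline{Q} = p^{\mu} Q/p^{\mu + 1} Q$ is torsion over $\mathbb{F}_p[[\GG]]$. Let $L$ be the dual of the unit ball of $V$. It is a quotient of $M \otimes \mathcal{O}$, and for $r > \mu$ we obtain a surjection $\overline{Q} \otimes \mathcal{O} \to L/pL$. The matrix $u = \left(\begin{smallmatrix} 1 & 1 \\ 0 & 1 \end{smallmatrix}\right)$ satisfies $(u^{p^r} - 1)^{k_0} = 0$ on $L$. Hence $u^{p^s}$ acts trivially on $L/pL$, where $s$ is minimal with $p^s \geq k_0 p^r$, and so does its normal closure $\GG(p^s)$. By \eqref{Harris}, $\dim V \ll_e k_0^2 p^{2r}$. As $\dim V \geq p^r \sum (k_f - 1)$, the lemma follows.
\end{proof}

\section{Interpolation in the Weight and the Slope}\label{interpsect}

\subsection{Generic Pairs}\label{genericsect}

Let $Y$ be a smooth connected rigid space. Let $\Tr$ be a linear map from $\TT \otimes \Tb_0$ to $\mathcal{O}(Y)$ that is a sum of $n$ ring homomorphisms at each point of a Zariski dense set. Then $\Tr$ is a pseudocharacter of a commutative ring. It is therefore a sum of $n$ homomorphisms $\xi_1,\ldots,\xi_n$ into the integral closure of $\mathcal{O}(Y)$ in an algebraic closure of its fraction field. For $F \in \Ac$, and more generally with coefficients in $\Tb_0 \otimes \Tb_0$, we define the \emph{generic sum}
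\[\sum_{\xi_a(U) = \xi_b(U)} (\xi_a \otimes \xi_b)(F).\]
It is integral and Galois invariant, so it lies in $\mathcal{O}(Y)$. At a point where the $\xi_a$ specialise to distinct newforms, it specialises to a sum over a set of coincident pairs. We call these pairs \emph{generic on $Y$}. Outside a proper analytic subset of $Y$, every coincident pair is generic. If $Y$ is disconnected, we treat each component separately.

For a piece $X_i$, take the traces on the corresponding overconvergent forms of tame level $\Gamma_0(q')$, and sum them over $q' \mid q$ with the M\"{o}bius weights $\mu(q/q')$. The result $\Tr_i$ is analytic on $\WW^{\partial}$. At $\psi x^k$, with $k - 1$ greater than the slope, it is the sum over the forms in $\BB(k,\psi)$ of that slope. So there is a generic sum attached to $X_i$. In the same way, the ordinary cuspidal families and their duals give generic sums $O_F$ and $O_F^{\vee}$ on $\WW$. If $F$ is homogeneous of norm divisible by $p$, we put
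\[B_F = O_F + \sum_{i \geq 1} (\text{generic sum of $F$ attached to $X_i$}).\]
The $i$-th term is bounded by $|w|^{\alpha_i}$. So $B_F$ is a bounded analytic function on $\WW^{\partial}$, and it does not depend on $r$.

Averaging over $\psi$ enlarges radii of convergence. Let $\phi$ be analytic on $\WW^{\partial}$, and let $a \in \Z_p^{\times}$. Then
\begin{equation}\label{average}
k \mapsto a^{-k} \sum_{\psi \in \Psi_r} \psi^{-1}(a) \phi(\psi x^k) \quad \text{extends analytically to } |k| \leq p^{r - 3},
\end{equation}
and the extension is bounded by the supremum of $\phi$ on the circles containing $\Psi_r$. Indeed, $x^k$ is a character of $1 + p^{r - 1}\Z_p$ for all such $k$. The extension is the sum of $\kappa(a)^{-1} \phi(\kappa)$ over those $\kappa$ for which $\kappa x^{-k}$ has order $p$ on this subgroup. These $\kappa$ lie on the circles and form a finite \'{e}tale cover of the disc.

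\subsection{The Two-Variable Family}

For $\varepsilon \in \{0,1\}$, $\psi \in \Psi_r$, and $j,j' \in \N$, put $k = j + j' + 2 + \varepsilon$. We define the \emph{block} $\BB_{\varepsilon}(\psi;j,j')$ to be the set of $f \in \BB(k,\psi)$ whose slope lies in $(j,j + 1)$ if $\varepsilon = 0$, and equals $j + 1$ if $\varepsilon = 1$. The blocks partition the forms of slope in $(0,k - 1)$. By \eqref{AL}, conjugation maps $\BB_{\varepsilon}(\psi;j,j')$ to $\BB_{\varepsilon}(\psi^{-1};j',j)$.

Put $R_r = p^{\lfloor r/2 \rfloor - 3}$. Let $\Sc$ be the space of triples $(\chi,j,j')$ with $\chi \in \WW$ and $|j|,|j'| \leq R_r$ such that $\chi x^{j - j'}$ has order $p$ on $1 + p^{r - 1}\Z_p$. This is a finite \'{e}tale cover of the bidisc. For integers $j,j'$, we write $(\psi;j,j')$ for the point with $\chi = \psi x^{j' - j}$. The points with $j,j' \in \N$ are Zariski dense. By Fourier inversion, a function $G$ on these points extends analytically to $\Sc$ if and only if
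\begin{equation}\label{Fourier}
G_a(j,j') = a^{j - j'} \sum_{\psi \in \Psi_r} \psi^{-1}(a) G(\psi;j,j')
\end{equation}
extends analytically to the bidisc for every $a \in \Z_p^{\times}$.

\begin{proposition}\label{interpprop}
Let $t \in \TT \otimes \Tb_0$ be homogeneous of norm $\nu$. For each $\varepsilon$, the function
\[(\psi;j,j') \mapsto \nu^{-j} \sum_{f \in \BB_{\varepsilon}(\psi;j,j')} t(f)\]
extends analytically to $\Sc$. The extension is invariant under
\[(\chi,j,j') \mapsto (\chi, -1 - \varepsilon - j', -1 - \varepsilon - j).\]
\end{proposition}

\begin{proof}
Call the function $G$. For fixed $j$, it is a finite sum of the functions $\nu^{-j} \Tr_i(t)$, evaluated at $\chi x^{2j + 2 + \varepsilon}$. These are bounded by one on the circles, because the slopes are at least $j$. By \eqref{average}, $G_a(j,\cdot)$ is analytic and bounded by one on $|j'| \leq p^{r - 3}$.

Now write $t = U^n t_0$, where $t_0$ has norm $\nu_0$ prime to $p$. By \eqref{AL},
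\[\nu^{-j} t(f) = \chi(\nu_0) \nu_0^{-j'} t_0(\overline{f}) \left(\frac{p^{j' + 1 + \varepsilon}}{a_{\overline{f}}(p)}\right)^n,\]
and $\overline{f}$ has weight $\chi^{-1} x^{2j' + 2 + \varepsilon}$. So the same conclusion holds for $G_a(\cdot,j')$.

It follows that the coefficient of $\binom{j}{m} \binom{j'}{m'}$ in the Mahler expansion of $G_a$ has absolute value at most $p^{-(r - 3) \max(m,m')}$. On $|j| \leq R_r$ we have $|\binom{j}{m}| \leq (pR_r)^m$, and $pR_r < p^{(r - 3)/2}$. The expansion therefore converges on the bidisc.

For $j \in \N$, the extension agrees with the sum of the $\nu^{-j} \Tr_i(t)$ for all $j'$, including negative integers. So (E3) gives the invariance at the integer points with $k \geq 2$ and $j \geq k - 1$, and these are Zariski dense.
\end{proof}

Let $G_{\varepsilon,F}$ be the resulting generic sum on $\Sc$. Note that it carries the factor $\nu^{-j}$ when $F$ has norm $\nu$.

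\begin{lemma}\label{genericlemma}
A coincident pair $(f,g)$ with $\delta(f) \neq 0$ is generic on $\Sc$.
\end{lemma}

\begin{proof}
Choose $e \geq 1$ and $\mathfrak{m}_1 \in \delta\Tb_0$ with $\mathfrak{m}_1 = (p\delta)^e \mathfrak{m}$ in $\Tb_0[1/p\delta]$. By \eqref{degree}, the generic sum of $(p\delta)^e t \otimes 1$ equals the trace of $\mathfrak{m}_1 t$ on every block in which all coincident pairs are generic. These blocks are Zariski dense, so the two agree on all of $\Sc$. Distinct newforms are linearly independent as functions of $t$. Hence $f$ is the first member of exactly $\mathfrak{m}(f)$ generic pairs.
\end{proof}

Let $\PP(k,\psi)$ be the set of pairs in $\BB(k,\psi)^2$ that are generic on $\Sc$, together with the pairs of slope $0$ and $k - 1$ counted by $O_F$ and $O_F^{\vee}$.

\begin{lemma}
Let $F \in \Ac$ be homogeneous of norm $\nu$ with $p \mid \nu$. For $k \geq 2$,
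\begin{equation}\label{theta}
\sum_{(f,g) \in \PP(k,\psi)} F(f,g) = B_F(\psi x^k) - \nu^{k - 1} B_F(\psi x^{2 - k}) + \nu^{k - 1} E_F(k,\psi),
\end{equation}
where
\[E_F(k,\psi) = O_F(\psi x^{2 - k}) + O_F^{\vee}(\psi x^{2 - k}) - \nu^{-1} G_{1,F}(\psi;k - 2,-1).\]
\end{lemma}

\begin{proof}
Fix $j \in \N$. By Lemmas \ref{torsionlemma} and \ref{genericlemma}, for all but finitely many $j' \in \N$ every coincident pair in the block is generic on $\Sc$. The same is true for the pieces $X_i$. The two generic sums therefore agree for these $j'$, and by continuity for all $j' \in \Z$. So for every $k \in \Z$,
\[B_F(\psi x^k) = O_F(\psi x^k) + \sum_{\varepsilon} \sum_{j \geq 0} \nu^j G_{\varepsilon,F}(\psi;j,k - 2 - \varepsilon - j).\]
By the invariance in Proposition \ref{interpprop}, the terms with $j \geq k - 1$ add up to $\nu^{k - 1} (B_F - O_F)(\psi x^{2 - k})$. The remaining terms are the blocks of weight $k$, together with the term $\varepsilon = 1$, $j = k - 2$. Finally, the pairs in $\PP(k,\psi)$ of slope $k - 1$ contribute $\nu^{k - 1} O_F^{\vee}(\psi x^{2 - k})$.
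\end{proof}

\section{Counting Nongeneric Pairs}\label{linesect}

By an \emph{oblique line} we mean a line $(j,j') = (j_0 + bs, j_0' + b's)$, where $j_0,j_0' \in \N$ and $b,b'$ are coprime positive integers.

\begin{proposition}\label{lineprop}
There is a constant $L_0$ with the following property. For every large $r$ and each $\varepsilon$, there are at most $L_0$ oblique lines such that, outside a set of weights of density zero, every block $\BB_{\varepsilon}(\psi;j,j')$ containing a zero of $\delta$ has $(j,j')$ on one of these lines.
\end{proposition}

\begin{proof}
The product of $\delta(f)$ over a block is a polynomial in the traces of powers of $\delta$, so it is analytic on $\Sc$. Over the unit bidisc, $\Sc$ is the disjoint union of the sheets $\chi = \psi' \langle x \rangle^{j' - j}$ with $\psi' \in \Psi_r$. Let $\Delta(j,j')$ be the product on one sheet. By Lemma \ref{torsionlemma} and \eqref{AL}, it does not vanish identically on any line $j = j_0$ or $j' = j_0'$ with $j_0,j_0' \in \N$.

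Consider an irreducible component of the curve $\Delta = 0$. If it is a line with infinitely many points in $\N^2$, then it is oblique. If it is not a line, then it has finitely many singular points and points of inflection. Discarding small $p$-adic neighbourhoods of these affects a set of weights of arbitrarily small density. By compactness, its remaining points in $\Z_p^2$ lie on finitely many graphs $j' = \phi(j)$ or $j = \phi(j')$ on which the second divided differences of $\phi$ have constant nonzero absolute value. Take three integer points in $[0,n]^2$ on such a graph whose abscissae are congruent modulo $p^s$. Their determinant is a nonzero integer of size $O(n^2)$ and of $p$-adic absolute value $O(p^{-3s})$. This is impossible once $p^s$ exceeds a constant times $n^{2/3}$, so the graph has $O(n^{2/3})$ such points. The components other than oblique lines thus account for a set of weights of density zero.

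It remains to bound, independently of $r$, the number of oblique lines on which $\Delta$ vanishes. This suffices, as the sheets form $p - 1$ orbits under $\Gal(\overline{\Q}_p/\Q_p)$. By the symmetry between $j$ and $j'$, we may count only the lines with $p \nmid b$. If there are $L$ of these, then for each $j \in \N$ the function $\Delta(j,\cdot)$ has at least $L$ zeros in $\Z_p$, counted with multiplicity.

Now $\Delta(j,\cdot)$ is a product of functions $\Delta_i$, one for each piece $X_i$ that belongs to $j$. Each $\Delta_i$ is analytic on $\WW^{\partial}$, defined over $\Q_p$, and a product of at most $d$ values of $\delta$. Let $n_i$ be its number of zeros $j' \in \Z_p$ on our sheet. A zero at $1 + w = \zeta(1 + p)^{s_0}$, where $\zeta$ has order $p^{r - 1}$ and $s_0 \in \Z_p$, comes with its conjugates. It therefore gives a factor $\Phi_{p^{r - 1}}((1 + w)(1 + p)^{-s_0})$ of $\Delta_i$, where $\Phi_{p^{r - 1}}$ is the cyclotomic polynomial. This factor has supremum $p^{-1}$ on the circle, and valuation at least $r - 1$ at every weight $\psi x^k$. Hence, on our sheet and on each of its $\gg p^r$ conjugates, for every $k \geq j + 3$ there is a form $f$ on $X_i$ with
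\begin{equation}\label{small}
v(\delta(f)) \geq n_i (r - 2)/d.
\end{equation}

Let $k_0$ be a large constant, and let $e$ be an integer exceeding $2dA(k_0)$. Suppose that for every $j \leq k_0/4$ some $n_i$ is at least $e$. Taking all $k \in [k_0/2,k_0]$ in \eqref{small}, we obtain a set $\mathcal{X}$ with $\sum (k_f - 1) \gg k_0^3 p^r$. For $k_0$ large, this contradicts Lemma \ref{smalllemma} with exponent $1$. So there is some $j \leq k_0/4$ for which every $n_i$ is less than $e$. For this $j$, Lemma \ref{smalllemma} with exponent $e$, applied in weight $j + 3$, bounds the number of $i$ with $n_i \geq 1$. Therefore $L \leq \sum n_i \ll 1$.
\end{proof}

\section{A Trace Formula for Generic Pairs}\label{tracesect}

Let $P_n(t,\nu)$ be the coefficient of $X^n$ in $(1 - tX + \nu X^2)^{-1}$. Thus
\[P_{k - 2}(\gamma + \overline{\gamma}, \gamma\overline{\gamma}) = \frac{\gamma^{k - 1} - \overline{\gamma}^{k - 1}}{\gamma - \overline{\gamma}}.\]

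\begin{theorem}\label{tracethm}
There is a set $\LL$ of primes, of positive density, such that the following holds for all large $r$ and all $\psi \in \Psi_r$. Let $\ell \in \LL$, let $\ell' \equiv 1 \pmod{pq}$ be prime, and put
\[\Pi = (T_{\ell} \otimes 1)(T_{\ell'} \otimes 1 - 1 \otimes T_{\ell'}).\]
If $F \in \Pi\Ac$ is homogeneous of norm $\nu$ with $p \mid \nu$, then there are complex numbers $H(t)$ such that
\[\sum_{(f,g) \in \PP(k,\psi)} F(f,g) = \sum_{\substack{t \in \Z \\ t^2 < 4\nu}} H(t) P_{k - 2}(t,\nu) \qquad \text{for all } k \geq 2.\]
\end{theorem}

\subsection{A Rationality Criterion}

\begin{lemma}\label{BDlemma}
Let $J,H \geq 2$, and let $R$ be large in terms of $J$ and $H$. Let
\[u(k) = \sum_{i = 1}^{J} \beta_i^k g_i(k),\]
where $1/H \leq |\beta_i| \leq 1$ and each $g_i$ is analytic on $|k| \leq R$. Suppose that for large $k$, $u(k)$ is an algebraic integer with $|u(k)|_{\infty} \ll H^k$, and that $u(k) \in \Z$ outside a set of upper density less than $1/(32J^2)$. Then for large $k$,
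\[u(k) = \sum_{\gamma \in \Gamma} c_{\gamma}(k) \gamma^k.\]
Here the $c_{\gamma}$ are nonzero polynomials, and $\Gamma$ is a finite Galois stable set of algebraic integers. Each $\gamma \in \Gamma$ has degree at most $J$ and satisfies $|\gamma - \beta_i| \leq R^{-1/J}$ for some $i$.
\end{lemma}

\begin{proof}
After a shift, we may assume that the hypotheses hold for all $k \geq 0$. Let $S$ be the shift operator, and put $Q(X) = \prod (X - \beta_i)$. Taking a first difference divides the supremum norm on $|k| \leq R$ by at least $R$. So if $\phi = \sum \beta_i^k \phi_i$ and each $\phi_i$ has norm at most $A$, then
\begin{equation}\label{Schwarz}
|Q(S)^n \phi(k)| \leq A R^{-n} \qquad (k,n \in \N).
\end{equation}
In particular, if $\phi$ vanishes at $0,\ldots,n - 1$, then $|\phi(n)| \leq A R^{1 - n/J}$.

Call $k$ \emph{bad} if one of $u(k),\ldots,u(k + 8J - 1)$ is not in $\Z$. The bad integers have upper density less than $1/(4J)$. Let $n_0$ be a large multiple of $4J$. By Siegel's lemma, there are $2n_0$ integers $c_{ab}$, not all zero and of size $O(n_0 (2H)^{n_0})$, such that
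\[\phi(k) = \sum_{0 \leq a < n_0/(4J)} \ \sum_{0 \leq b < 8J} c_{ab} \binom{k}{a} u(k + b)\]
vanishes at every good $k < n_0$. Suppose that $n \geq n_0$ is the least good integer with $\phi(n) \neq 0$. Multiply $\phi(k)$ by $\prod (k - k')$, taken over the bad $k' < n$. The result vanishes at $0,\ldots,n - 1$, and has $A \ll p^n R^{n/(2J)}$. At $k = n$ the multiplier divides $n!$. Hence
\[|\phi(n)| \ll p^{2n} R^{-n/(2J)}, \qquad |\phi(n)|_{\infty} \ll n^2 (2H)^{2n},\]
with constants independent of $n_0$. For $R$ and $n_0$ large, this is impossible for a nonzero integer. So $\phi$ vanishes at every good integer.

Given any $k_1$, multiply $\phi(k)$ instead by $\prod (k - k')$ over the bad $k'$ in $(k_1,k_1 + Jn]$, of which there are fewer than $n/3$ for large $n$. Only the constant term of $Q^n$ survives in \eqref{Schwarz} at $k_1$. We obtain $|\phi(k_1)| \ll (pH)^{Jn} R^{-2n/3}$, which tends to zero. So $\phi$ vanishes identically.

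This is a linear recurrence for $u$ with coefficients in $\Q[k]$. Starting from a large good integer, it shows that $u(k)$ is rational, and hence in $\Z$, for all large $k$. Shift again, and repeat the first argument with $\phi(k) = \sum_{b < 2n_0} c_b u(k + b)$. The two bounds are now $R^{-n/J}$ and $n^2 H^{6n}$, so we obtain a recurrence with constant coefficients. This gives the stated form of $u$, and the $\gamma$ are algebraic integers by Fatou's lemma.

Each $\gamma^k$ is a linear combination of shifts of $u$, so \eqref{Schwarz} gives $|Q(\gamma)| \leq 1/R$. Thus $\gamma$ is within $R^{-1/J}$ of some $\beta_i$. If $\gamma$ had degree $n > J$, then at least $n(n - 1)/J^2$ ordered pairs of its conjugates would be within $R^{-1/J}$ of each other. Its discriminant is a nonzero integer of size at most $(2H)^{n(n - 1)}$, so this is impossible for large $R$.
\end{proof}

\subsection{Finite Exponential Sums}

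Let $\Sigma(\nu)$ be the set of $\gamma \in \Z_p^{\times}$ that are either rational numbers or imaginary quadratic integers of norm $\nu$.

\begin{proposition}\label{expprop}
Let $F \in \Ac$ be homogeneous of norm $\nu$ with $p \mid \nu$, let $r$ be large in terms of $\nu$, and let $\psi \in \Psi_r$. As a function of $k$, $B_F(\psi x^k)$ is a finite sum of terms $c(k) \gamma^k$, and $E_F(k,\psi)$ is a finite sum of terms $c(k) \gamma^{-k}$, where $\gamma \in \Sigma(\nu)$ and the $c$ are polynomials.
\end{proposition}

\begin{proof}
Order the lines from Proposition \ref{lineprop}, for both values of $\varepsilon$, so that the numbers $h = b + b'$ satisfy $h_1 \leq h_2 \leq \cdots$. The weights on a line form a progression of difference $h$. Put $J_n = 2 + h_1 + \cdots + h_n$, and let $n \geq 0$ be minimal such that $\sum_{i > n} 1/h_i < 1/(32J_n^2)$. Minimality gives $h_i \leq 64 L_0 J_{i - 1}^2$ for $i \leq n$. So $J = J_n$ is bounded independently of $r$.

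Apply Section \ref{genericsect} to the restriction of $\Sc$ to each of the first $n$ lines. For large $k$, define $\PP^+(k,\psi)$ from $\PP(k,\psi)$ by using, in the blocks on these lines, the pairs that are generic on the line. By Lemma \ref{genericlemma} and Proposition \ref{lineprop}, the sets $\PP^+(k,\psi)$ contain all coincident pairs, for all $\psi$, outside a set of weights of upper density less than $1/(32J^2)$. For such weights and any $a \in \Z_p^{\times}$, Galois invariance shows that
\[u(k) = \sum_{\psi \in \Psi_r} \psi^{-1}(a) \sum_{(f,g) \in \PP^+(k,\psi)} F(f,g)\]
lies in $\Z$. For every large $k$, it is an algebraic integer with $|u(k)|_{\infty} \ll k^2 \nu^{k/2}$.

By \eqref{theta}, \eqref{average}, and \eqref{Fourier}, we have $u(k) = \sum_{i \leq J} \beta_i^k g_i(k)$ with each $g_i$ analytic on $|k| \leq R_r/J$. The term $B_F(\psi x^k)$ gives $\beta_1 = a$. The other two terms in \eqref{theta} give $\beta_2 = \nu/a$. The correction along a line is $\nu^j a^{j' - j}$ times an analytic function of $s$, and so gives the $h$ roots of $\beta^h = \nu^b a^{b' - b}$. These satisfy
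\[|\nu| < |\beta| < 1, \qquad (\beta^2/\nu)^h = (a^2/\nu)^{b' - b}.\]

For large $r$, Lemma \ref{BDlemma} applies with $H = \nu$. The conjugates of each $\gamma \in \Gamma$ have complex absolute value at most $\sqrt{\nu}$, so $\Gamma$ lies in a finite set independent of $r$. When $r$ is large, the approximate relations that the $\gamma$ inherit from the $\beta_i$ are therefore exact.

Let $\gamma$ be close to $\beta_1$ or $\beta_2$. If a conjugate $\gamma'$ were close to one of the other $\beta_i$, then $(\gamma'^2/\nu)^h = (\gamma^2/\nu)^{\pm(b' - b)}$. Conjugates have equal height and $|b' - b|_{\infty} < h$, so $\gamma^2/\nu$ would be a root of unity. But it is not a $p$-adic unit. Hence every conjugate of $\gamma$ is close to $\beta_1$ or $\beta_2$, and so equals $\gamma$ or $\nu/\gamma$. Thus $\gamma$ is rational, or is quadratic of norm $\nu$ with both conjugates of modulus $\sqrt{\nu}$. In either case, whichever of $\gamma$ and $\nu/\gamma$ is a $p$-adic unit lies in $\Sigma(\nu)$.

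Finally, suppose that a sum $\sum \beta_i^k \phi_i(k)$, with each $\phi_i$ continuous on $\Z_p$, vanishes for large $k$. Then so does its part with any given value of $|\beta_i|$. To see this, divide by the $k$-th power of a largest $\beta_i$, take $k = k_1 + m!$ with $m \to \infty$, and induct. We may therefore equate the parts of absolute value $1$, and those of absolute value $|\nu|$, in our two expressions for $u$. Fourier inversion in $a$ completes the proof.
\end{proof}

We use this together with an identity principle. Let $\phi$ be a bounded analytic function on a component of $\WW^{\partial}$, or an element of $\widetilde{\Lambda}$. Suppose that $\phi = \sum c_{\gamma}(k) \kappa(\gamma)$ at infinitely many points of weight $\kappa = \psi x^k$, with $\psi$ fixed. These points lie in an affinoid, so the identity holds everywhere, with $k$ replaced by $\log(1 + w)/\log(1 + p)$. A bounded function that vanishes at all the zeros of $\log(1 + w)$ is zero. Hence $\phi = \sum c_{\gamma}(0) \kappa(\gamma)$.

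Since $B_F$ does not depend on $r$, we deduce that for \emph{every} homogeneous $F$ with $p \mid \nu$ there is a finite expansion
\begin{equation}\label{Bfinite}
B_F(\kappa) = \sum_{\gamma \in \Sigma(\nu)} c_{\gamma} \kappa(\gamma) \qquad (\kappa \in \WW^{\partial}).
\end{equation}

\subsection{The Boundary Term}

Fix a component of $\WW$. Consider the homomorphisms $y = \xi \otimes \xi'$ from $\Ac$ to $\widetilde{\Lambda}$, where $\xi,\xi'$ are ordinary families or duals of them, and $\xi(U) = \xi'(U)$. Write $\alpha_y$ for this common value, and $U$ for $U \otimes 1$. We call an integer linear combination $e$ of these $y$ \emph{admissible} if, for every monomial $F$ whose norm $\nu$ is divisible by $p$, $e(F)$ is a linear combination of the $\kappa(\gamma)$ with $\gamma \in \Sigma(\nu)$.

\begin{lemma}\label{killlemma}
If $e$ is admissible, then there is a Galois number field $\Kb$ such that $e$ vanishes on $\Pi\Ac$ whenever $\ell' \equiv 1 \pmod{pq}$ and $\ell$ is a large prime whose Frobenius in $\Kb$ is a complex conjugation.
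\end{lemma}

\begin{proof}
The functions $\kappa(\gamma)$, with $\gamma$ taken modulo roots of unity, are linearly independent. We begin with an observation. Suppose that a combination of $n$ distinct homomorphisms $y$, with nonzero coefficients and $y(U) \neq 0$, maps $U\Ac$ into a subring $\mathcal{R}$. Its vectors of values at $(UF,\ldots,U^{n + 1}F)$ span a space of dimension at most $n$, so they satisfy a linear relation over $\mathcal{R}$. By linear independence of the $y$, there are $c_i \in \mathcal{R}$ with $c_0 \neq 0$ such that $\sum c_i y(U)^i = 0$ for each of them.

Apply this to $e$, with $\mathcal{R}$ the span of the $\kappa(\gamma)$ for algebraic $\gamma \in \Z_p^{\times}$. Let $\Kb$ contain every $\gamma$ that appears in the $c_i$. We claim that every $\gamma \in \Sigma(\nu)$ appearing in some $e(F)$ lies in $\Kb$. If not, choose $\sigma \in \Gal(\overline{\Q}/\Kb)$ with $\sigma\gamma = \overline{\gamma}$. Since $\sum c_i e(U^i F) = 0$ and $c_0 \neq 0$, some $\gamma'$ appearing in $e(U^i F)$ with $i \geq 1$ agrees with $\gamma$ up to $\Kb^{\times}$ and roots of unity. Then $\sigma\gamma'/\gamma'$ and $\sigma\gamma/\gamma$ have the same valuation. But the first has valuation $0$ or $v(\nu) + i$, and the second has valuation $v(\nu)$. This proves the claim.

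The prime $\ell$ is inert in every imaginary quadratic subfield of $\Kb$. So if $\ell$ divides the norm of $F$ to an odd power, only rational $\gamma$ appear in $e(F)$. Let $y^-$ and $e^-$ be obtained from $y$ and $e$ by changing the signs of $T_{\ell} \otimes 1$ and $1 \otimes T_{\ell}$. Then only rational $\gamma$ appear in the values of $e - e^-$ on $U\Ac$.

Suppose that $y$ occurs in $e$ and $y(T_{\ell} \otimes 1) \neq 0$. For large $\ell$, our finitely many homomorphisms are separated by the variables at primes other than $\ell$, so $y$ occurs in $e - e^-$. By the observation, there is a nontrivial relation $\sum c_{i,\gamma} \kappa(\gamma) \alpha_y^i = 0$ in which the $\gamma$ are positive rational $p$-adic units. If $\xi$ or $\xi'$ came from a cuspidal family, we could specialise that family to large classical weights $x^k$, where $|\alpha_y|_{\infty} = p^{\pm(k - 1)/2}$. The terms of the relation would then have distinct exponential rates of growth, which is impossible. So $\xi$ and $\xi'$ both come from Eisenstein families. Both send $T_{\ell'}$ to $1 + \kappa(\ell')/\ell'$, and hence $y(\Pi) = 0$.
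\end{proof}

\begin{proof}[Proof of Theorem \ref{tracethm}]
By (E1) and (E4), there is a finite set $\EE$ of combinations $e$, independent of $r$, with the following property. For each $\psi$ and all but finitely many $k$, the map $F \mapsto E_F(k,\psi)$ is a specialisation of some $e \in \EE$ at $\psi x^{2 - k}$. Here we omit the $k$ at which two distinct functions $\xi(U)$ take the same value.

Each inadmissible $e \in \EE$ fails the definition for some particular $F$. For large $r$, Proposition \ref{expprop} applies to these finitely many $F$. By the identity principle, an inadmissible $e$ then occurs for only finitely many $k$. Let $\LL$ be the set of primes furnished by Lemma \ref{killlemma} for the compositum of the fields $\Kb$. For $F \in \Pi\Ac$, we find that $E_F(k,\psi)$ vanishes for all large $k$, and so for all $k$ by continuity.

By \eqref{theta} and \eqref{Bfinite},
\[\sum_{(f,g) \in \PP(k,\psi)} F(f,g) = \sum_{\gamma \in \Sigma(\nu)} c_{\gamma} \psi(\gamma) \gamma \left(\gamma^{k - 1} - (\nu/\gamma)^{k - 1}\right).\]
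The numbers $\gamma$ and $\nu/\gamma$ are all distinct, and the left-hand side has complex absolute value $O(k^2 \nu^{k/2})$. A rational $p$-adic unit $\gamma$ cannot satisfy $\gamma^2 = \nu$, so one of $\gamma$ and $\nu/\gamma$ exceeds $\sqrt{\nu}$ in modulus. Hence only imaginary quadratic $\gamma$ occur, which is the theorem.
\end{proof}

\section{Proof of Theorem \ref{padicthm}}\label{Siegelsect}

Fix a large $r$ and $\psi \in \Psi_r$.

\begin{proposition}\label{twistprop}
If $(f_0,g_0) \in \PP(k,\psi)$ for some $k$ and $f_0$ does not have complex multiplication, then $\rho_{g_0}$ is a twist of $\rho_{f_0}$.
\end{proposition}

\begin{proof}
The representation $\rho_{f_0}$ is irreducible on every open subgroup. So it suffices to show that $a_{f_0}$ and $a_{g_0}$ agree at all primes congruent to $1$ modulo some integer. We may thus assume that they differ at a prime $\ell' \equiv 1 \pmod{pq}$. By \cite{Se81}, there is $\ell \in \LL$ with $a_{f_0}(\ell) \neq 0$. Put $D = \ell\ell'$ and
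\[\varpi(f,g) = D^{1 - k} |\Pi(f,g)|_{\infty}^2 = D^{1 - k} \psi^{-1}(D) \Pi(f,g)^2.\]
These weights are nonnegative and bounded, and $\varpi(f_0,g_0) > 0$.

\emph{Step 1: a Siegel modular form.} For a holomorphic function $\FF(\tau,z,\tau')$ on the Siegel upper half-space of degree two, there are differential operators $\DD_n$, followed by restriction to $z = 0$, with
\[\DD_n e(m\tau + tz + m'\tau') = P_n(t,mm') e(m\tau + m'\tau').\]
They intertwine the action of $\SL_2(\R) \times \SL_2(\R) \subset \Sp_4(\R)$ in weight $2$ with its action in weight $(n + 2,n + 2)$, and the functions $\DD_n \FF$ determine $\FF$; see \cite[\S 3]{EZ} and \cite{Ib}.

Let $f^{\flat} = \sum_{(m,q) = 1} a_f(m) e(m\tau)$, which has level $q^2 p^r$. Write $f^{\flat} = f' + f''$, where $f'$ contains the terms with $p \mid m$. For $m,m'$ coprime to $q$ with $p \mid m$ and $p \nmid m'$, apply Theorem \ref{tracethm} to $\Pi^2 (T_m \otimes T_{m'})$. We obtain numbers $A'(m,t,m')$, indexed by $t \in D^{-1}\Z$ with $t^2 < 4mm'$, such that for all $k \geq 2$,
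\[\sum_{\PP(k,\psi)} \varpi(f,g) a_f(m) \overline{a_g(m')} = \sum_t A'(m,t,m') P_{k - 2}(t,mm').\]
If $t = 2\sqrt{mm'} \cos\theta_t$, then
\begin{equation}\label{sine}
P_{k - 2}(t,mm') = (mm')^{k/2 - 1} \frac{\sin((k - 1)\theta_t)}{\sin\theta_t}.
\end{equation}
The angles $\pm\theta_t$ are spaced $\gg (mm')^{-1/2}$ apart. Taking mean squares over $k$ up to a large multiple of $\sqrt{mm'}$, Ingham's inequality and Deligne's bound show that $A'$ has polynomial growth. So $\FF' = \sum A'(m,t,m') e(m\tau + tz + m'\tau')$ is holomorphic, and
\[\DD_{k - 2} \FF' = \sum_{\PP(k,\psi)} \varpi(f,g) f'(\tau) \overline{g}''(\tau').\]

It follows that $\FF'$ is invariant in weight $2$ under $\Gamma_1(q^2 p^{r + 1}) \times \Gamma_1(q^2 p^{r + 1})$. It is also invariant under $z \mapsto z + D$. Its stabiliser thus meets the four long root subgroups of $\Sp_4(\Z)$, and one short root subgroup, in subgroups of finite index. Taking commutators gives the other three short roots. The stabiliser therefore has finite index \cite{Ti}, and so is a congruence subgroup \cite{BMS}.

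Averaging over $\Gamma_1(q^2 p^r)$ is the orthogonal projection to the newvector at $p$. In the Kirillov model, the part of $f^{\flat}$ with $p^i \parallel m$ has squared norm proportional to $p^{-i}$. So the averages of $f'$ and $f''$ are $p^{-1} f^{\flat}$ and $(1 - p^{-1}) f^{\flat}$. Averaging $\FF'$ in both variables and rescaling, we obtain a Siegel modular form $\FF$ of weight $2$, of some level $N$ divisible by $pq$, such that
\[\DD_{k - 2} \FF = \sum_{\PP(k,\psi)} \varpi(f,g) f^{\flat}(\tau) \overline{g}^{\flat}(\tau') \qquad (k \geq 2).\]
Its Fourier coefficients $A(m,t,m')$ are supported on $m,m' \in \N$ and $t^2 \leq 4mm'$, with $t$ of bounded denominator.

\emph{Step 2: the singular coefficients.} Put $\lambda_f(m) = a_f(m) m^{(1 - k)/2}$. For $m,m' \geq 1$ coprime to $q$, let
\[\sigma_k(m,m') = \sum_{\PP(k,\psi)} \varpi(f,g) \lambda_f(m) \overline{\lambda_g(m')}.\]
By \eqref{sine}, whose limiting cases are $\theta = 0$ and $\theta = \pi$,
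\begin{equation}\label{shape}
\sigma_k(m,m') = \left(c(m,m') + (-1)^k c'(m,m')\right)(k - 1) + \sum_{0 < \theta < \pi} b_{\theta} \sin((k - 1)\theta).
\end{equation}
The sum is finite, and $\sqrt{mm'} \, c(m,m') = A(m,2\sqrt{mm'},m')$.

By the Siegel operator, $h(\tau) = \sum_{n \geq 0} A(n,2n,n) e(n\tau)$ is a modular form of weight $2$ on $\Gamma_1(N)$. Our pairs are coincident, so $\lambda_f(p) \overline{\lambda_g(p)} = 1$, and hence $\sigma_k(pn,pn) = \sigma_k(n,n)$. Therefore $U_p h - ph$ is constant, and so is zero. As $p$ is not an eigenvalue of $U_p$ on cusp forms of weight $2$, $h$ is an Eisenstein series. For every prime $\ell_1 \equiv 1 \pmod{N}$, we thus have $T_{\ell_1} h = (1 + \ell_1) h$, which gives
\[c(\ell_1,\ell_1) = (1 + \ell_1^{-1}) c(1,1).\]
The binary forms $(\ell_1 X + Y)^2$ and $(X + \ell_1 Y)^2$ are equivalent to $(X + Y)^2$ under unipotent matrices congruent to $1$ modulo $N$. Hence
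\[c(\ell_1^2,1) = c(1,\ell_1^2) = \ell_1^{-1} c(1,1).\]

\emph{Step 3: positivity.} Since $\psi(\ell_1) = 1$, the number $\lambda_f(\ell_1)$ is real, and its square is $\lambda_f(\ell_1^2) + 1$. So
\begin{multline*}
\sum_{\PP(k,\psi)} \varpi(f,g) \left(\lambda_f(\ell_1) - \lambda_g(\ell_1)\right)^2 \\
= \sigma_k(\ell_1^2,1) + \sigma_k(1,\ell_1^2) + 2\sigma_k(1,1) - 2\sigma_k(\ell_1,\ell_1).
\end{multline*}
This sequence has the shape \eqref{shape}, and by Step 2 its coefficient $c$ is zero. It is nonnegative, so its coefficient $c'$ is zero too. What remains is a nonnegative almost periodic sequence of mean zero, which must vanish identically. As $\varpi(f_0,g_0) > 0$, we conclude that $a_{f_0}(\ell_1) = a_{g_0}(\ell_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{padicthm}]
Part (1) was proved after Lemma \ref{torsionlemma}. By Proposition \ref{inputprop}(4), the forms $f \in \BB(k,\psi)$ with $k \geq 2$ and $\delta(f) \neq 0$, together with their twists by powers of $\omega$, are Zariski dense in $\Spec \Tb[1/p\delta]$. The points above them are therefore dense in the finite \'{e}tale cover given by $\Spec(\Tb \otimes_{\Lb} \Tb)$. These points are twists of coincident pairs $(f,g)$ in which $f$ does not have complex multiplication. By Lemma \ref{genericlemma} and Proposition \ref{twistprop}, the function $\tr^2/\det$ is the same at the two members of each such pair. This is a closed condition, so it holds on the whole cover, which proves (2).
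\end{proof}

\section{Consequences and Conjectures}\label{consect}

\subsection{Spectral Multiplicity}

Let $q$ be odd, and let $s(q)$ be the number of primes whose square divides $q$. If a newform and its twist by a quadratic character both have level dividing $q$, then the square of the conductor of the character divides $q$. So Theorem \ref{mainthm} gives, for $T_p$, the bound that Humphries proposed for the Laplacian.

\begin{proposition}
For odd $q$ and odd $p \nmid q$, all but at most $C(p,q)$ of the eigenvalues of $T_p$ on the newspace of weight $k$ and level $q$ have multiplicity at most $2^{s(q)}$.
\end{proposition}

Some exceptions are necessary. The field $\Q(\sqrt{-23})$ has class number $3$, and so gives three CM newforms of level $23^2$ in every even weight. No two are quadratic twists of each other, yet all three have $a_f(5) = 0$. We expect this to be the only persistent phenomenon.

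\begin{conjecture}
If $k$ is sufficiently large in terms of $p$ and $q$, then every exceptional newform in Theorem \ref{mainthm} has complex multiplication.
\end{conjecture}

\subsection{Hecke Fields and Distinguishing Newforms}

\begin{proposition}
Let $q$ be squarefree and let $p \nmid q$ be odd. If the Hecke field of $f \in \BB_k^{\ast}(\Gamma_0(q))$ has degree greater than $C(p,q)$, then $a_f(p)$ is a simple eigenvalue of $T_p$ on the newspace, and it generates the Hecke field.
\end{proposition}

\begin{proof}
If $f$ shared its eigenvalue with another newform, then so would each Galois conjugate of $f$, contrary to Corollary \ref{maincor}. In particular, an automorphism that fixes $a_f(p)$ fixes $f$.
\end{proof}

Thus if the newforms of level one and weight $k$ form a single Galois orbit, and $k$ is large in terms of $p$, then the characteristic polynomial of $T_p$ is irreducible. Chow and Ghitza \cite[Conjecture 4.1]{CG} predict that for squarefree $q$ and large $k$, newforms are distinguished by their eigenvalues at primes up to the least prime not dividing $q$. When $q$ is even, Corollary \ref{maincor} proves this after the removal of a bounded number of forms in each weight. When $q$ is odd, it does so with the least odd prime not dividing $q$.

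\subsection{The Prime $2$ and the Laplacian}

The results that we use from \cite{DY}, \cite{Fu}, and \cite{Pa} are written for odd primes. We expect Theorem \ref{mainthm} to hold for $p = 2$, but we have not proved this. Our argument rests on the integrality of Hecke eigenvalues, which has no known counterpart for general Maa\ss{} forms, and it gives no improvement to the bound $O(t/\log t)$ for the Laplacian.

\end{document}
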